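\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Lattice points in almost all ellipsoids]{Lattice points in almost all ellipsoids\\ of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the lattice point remainder of a typical ellipsoid has an exponent exponentially close,
in terms of the dimension, to the least possible. Thus, there is a number $c>0$ such that when $n$ is large, almost
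every positive definite quadratic form $Q$ in $n$ variables satisfies
\[
\card\{x\in\Z^n:Q(x)\le R^2\}=V_QR^n+O\bigl(R^{(n-1)/2+\exp(-cn)}\bigr)
\]
for all $R\ge1$. Schmidt obtained the exponent $n/2+\varepsilon$ in 1960, and G\"otze has conjectured that
$(n-1)/2+\varepsilon$ is permissible. The proof combines a Bourgain--Guth decomposition with lower bounds for log
canonical thresholds.
\end{abstract}

\maketitle

\section{Introduction} The error made in approximating the number of lattice points in a large ellipsoid by its volume
is well understood in the worst case, at least in five or more dimensions. For a typical ellipsoid it is expected to be
far smaller, and indeed no larger than about the square root of the surface area. In this paper we prove such a bound,
up to a loss in the exponent that decays exponentially with the dimension.

Let $\mathcal Q$ be the space of real quadratic forms in $n$ variables, equipped with a Euclidean norm and with
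Lebesgue measure, and let $\mathcal P$ be the cone of positive definite forms. When $Q\in\mathcal P$, write $V_Q$ for
the volume of the ellipsoid $Q(x)\le1$, and put
\[
\Delta(Q;R)=\card\{x\in\Z^n:Q(x)\le R^2\}-V_QR^n .
\]
Throughout, we write $\eta=\exp(-2^{-29}n)$.

\begin{theorem}\label{theorem1.1}
Suppose that $n$ is sufficiently large. Then for almost all $Q\in\mathcal P$, one has
\begin{equation}\label{1.1}
\Delta(Q;R)\ll_QR^{(n-1)/2+\eta}\qquad(R\ge1).
\end{equation}
\end{theorem}

Landau \cite{Lan1924} showed that $\Delta(Q;R)\ne o(R^{(n-1)/2})$ for every $Q$, so the exponent in \eqref{1.1} cannot
be lowered by more than $\eta$. The eigenvalues of a flat torus are the values of a quadratic form at integral points.
Theorem \ref{theorem1.1} therefore also bounds the remainder in Weyl's law for almost every flat torus.

By work of Bentkus and G\"otze \cite{BeG1997} and G\"otze \cite{Got2004}, one has $\Delta(Q;R)\ll R^{n-2}$ for all $Q$
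when $n\ge5$, and this is sharp for rational forms. The bound $O(R^{n/2+\varepsilon})$ was obtained for almost all
diagonal forms by Jarn\'ik \cite{Jar1928}, and for almost all forms by Schmidt \cite{Sch1960}. G\"otze \cite{Got1998}
conjectured that $\Delta(Q;R)\ll R^{(n-1)/2+\varepsilon}$ for almost all $Q$. Bounds of this strength are known in mean
square over families of forms (see \cite{HIW2004,Hol2013,Kel2015,PT2002}), and Kelmer \cite{Kel2015} deduced the
conjectured bound along lacunary sequences of radii. A second moment is too weak to control all radii at once, however.
Theorem \ref{theorem1.1} reduces the excess $\frac12$ in Schmidt's exponent to $\eta$. It stops short of G\"otze's
conjecture, which we do not prove in any fixed dimension.

The theorem follows from an estimate for the large values of an exponential sum. Fix a smooth function $\psi$,
supported in $(\frac14,4)$ and equal to $1$ on $[\frac12,2]$. Write $e(z)={\rm e}^{2\pi{\rm i}z}$, and define
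\begin{equation}\label{1.2}
S(Q)=S(Q;M,R)=\sum_{\xi\in\Z^n}\psi\bigl(Q(\xi)^{1/2}/M\bigr)e\bigl(RQ(\xi)^{1/2}\bigr).
\end{equation}

\begin{theorem}\label{theorem1.2}
Suppose that $n$ is sufficiently large, and let $\Omega$ be a closed ball contained in $\mathcal P$. Then whenever
$R\ge2$ and $1\le M\le R^{n/2}$, one has
\[
\mes\{Q\in\Omega:|S(Q;M,R)|>M^{(n+1)/2}R^\eta\}\ll R^{-1-\eta}M^{-1}.
\]
\end{theorem}

If $R=M^K$, then Theorem \ref{theorem1.2} would follow from square-root cancellation in the moment of order $2p$ with
$p\ge\min\{K+1,1/\eta\}$. We must therefore handle exponentially high moments, whereas the mean value formula of Rogers
\cite{Rog1955} is limited to orders below $n$. We use that formula in \S2 for bounded $K$. In \S3 we apply the method
of Bourgain and Guth \cite{BoG2011} to pass to products of $p$ subsums whose frequencies point in generic directions.
In \S4 we estimate the mean values of such products for $p$ up to a small multiple of $n^2$, using convexity together
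with the theorem of Guo and Zhang \cite{GZ2019} on Parsell--Vinogradov systems.

The main step comes in \S5. An off-diagonal term is large only when its phase is nearly stationary on a large set of
forms. If there are many such terms, then they lie in a family of large dimension. We differentiate along this family,
as in the classical arguments of Bertini and Terracini, to obtain a large linear space of functions that are
simultaneously small on a large set. This is ruled out by a bound for a log canonical threshold, which by
semicontinuity need be checked at only one configuration. The proofs of both theorems are completed in \S6.

We assume from now on that $n$ exceeds a suitable absolute constant, and we make no attempt to optimise numerical
values. Implicit constants may depend on $n$, $p$, $\psi$, $\Omega$ and any configuration $(Q_0,\mathbf u)$ that has
been fixed, but never on $M$, $R$ or the cube $\tau$ introduced in \S3. Statements involving $A$ hold for each fixed
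$A>0$. We write $k=\dim\mathcal Q$ and $d=\lfloor n/4\rfloor$.

\section{An auxiliary mean value estimate}
We first dispose of moments of bounded order.

\begin{lemma}\label{lemma2.1}
Suppose that $p\in\mathbb N$, that $n$ is sufficiently large in terms of $p$, and that $1\le M\le R^{n/2}$. Then
\[
\int_\Omega|S(Q;M,R)|^{2p}\d Q\ll M^{np}.
\]
\end{lemma}

\begin{proof}
Put $f(\xi)=\psi(|\xi|/M)e(R|\xi|)$. Since $S(t^2Q;M,R)=S(Q;M/t,Rt)$, it suffices to bound the mean of
$|\sum_{\xi\in\Lambda}f(\xi)|^{2p}$ over all unimodular lattices $\Lambda$, when $M,R\gg1$ and $M\ll R^{n/2}$. We have
$\|f\|_2\ll M^{n/2}$. On using the decay of the Fourier transform of the sphere when $R/2\le|x|\le2R$, and integrating
by parts otherwise, we also obtain
\begin{equation}\label{2.1}
\widehat f(x)\ll\beta M^{n/2}(1+|x|/R)^{-A},\quad\text{where}\quad\beta^2=MR^{1-n}\ll R^{1-n/2}.
\end{equation}

Let $\Phi$ be the tensor product of $p$ copies of $f$ and $p$ copies of $\overline f$. For a rational subspace
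$U\subseteq\R^{2p}$, let $H(U)$ be the covolume of $U\cap\Z^{2p}$, and let $\nu_U$ be $H(U)^{-n}$ times Euclidean
measure on $U\otimes\R^n$. Rogers' formula \cite{Rog1955} states that for $2p<n$ the mean in question is $\sum_UI(U)$,
where $I(U)=\int\Phi\d\nu_U$. Since $H(U)=H(U^\perp)$, we also have $I(U)=\int\widehat\Phi\d\nu_{U^\perp}$. Hence
\begin{equation}\label{2.2}
I(U)\ll H(U)^{-n}\min\{M^{n\dim U},M^{np}R^{2np}\}.
\end{equation}
The number of $U$ with $H(U)\le X$ is $O(X^{4^p})$, as one sees from Pl\"ucker coordinates. Thus the subspaces with
$\dim U\le p$ contribute $O(M^{np})$.

Suppose then that $\dim U>p$. For $E\subseteq\{1,\ldots,2p\}$, let $\rk E$ be the rank on $U$ of the coordinates
indexed by $E$. Choose $E$ to maximise $|E|-2\rk E$, so that $\rk E\le|E|/2$. Let $E'$ be the complement of $E$, and
let $W\subseteq\R^{E'}$ consist of the vectors of $U$ that vanish on $E$. Each set $G\subseteq E'$ has rank
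$\rk(E\cup G)-\rk E\ge|G|/2$ on $W$. By the matroid partition theorem \cite{Edm1965}, the set $E'$ is therefore the
union of two sets, each of which indexes a system of coordinates on $W$. Their complements in $E'$ are disjoint, and
each indexes a system of coordinates on $W^\perp\subseteq\R^{E'}$. The number of indices in neither complement is
\[
|E'|-2\dim W^\perp=2(\dim U-p)+|E|-2\rk E\ge2 .
\]
Coordinate projections send integral points to integral points, so in either system of coordinates $\nu_{W^\perp}$ is
at most Lebesgue measure. By Fourier inversion, Cauchy's inequality and \eqref{2.1}, the integral of $\Phi$ against any
translate of $\nu_W$ is thus $O(\beta^2M^{n|E'|/2})$. The remaining integration in $I(U)$ is over a set of measure
$O(M^{n\rk E})$, whence $I(U)\ll M^{np}R^{1-n/2}$. We take the geometric mean of this bound and the second bound in
\eqref{2.2}, giving the latter weight $1/(8p)$. This yields $I(U)\ll M^{np}H(U)^{-n/(8p)}$, and the sum over $U$
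converges when $n$ is large.
\end{proof}

\section{A reduction to multilinear mean values}
When $Q\in\Omega$, only vectors with $|\xi|\asymp M$ contribute to \eqref{1.2}, and we discard all others. We divide
the remaining vectors into $2n$ classes according to the position and sign of a largest coordinate. It suffices to
treat each class separately. After a signed permutation of the coordinates, we may suppose that $|\xi_i|\le\xi_n$ for
all $i$.

Put $\mathbb A=\{u\in\R^n:u_n=1\}$ and $\mathbb I=[0,1]^{n-1}\times\{1\}$, and write $\overline v=v/v_n$. When $\tau$
is a half-open dyadic subcube of $[-2,2)^{n-1}\times\{1\}$, let $S_\tau(Q)$ be the contribution to \eqref{1.2} of those
$\xi$ in our class with $\overline\xi\in\tau$. We denote the side of $\tau$ by $\delta$. Let $g_\tau$ be the linear map
that acts on $\mathbb A$ by a dilation and a translation, and takes $\mathbb I$ to the closure of $\tau$. Put
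$Q_\tau=Q\circ g_\tau$. The forms $Q_\tau$ with $Q\in\Omega$ lie in a fixed compact set $\mathcal K$ of forms positive
on $\mathbb I$. On substituting $v=M^{-1}g_\tau^{-1}\xi$, we obtain
\begin{equation}\label{3.1}
S_\tau(Q)=\sum_v\psi\bigl(Q_\tau(v)^{1/2}\bigr)e\bigl(RMQ_\tau(v)^{1/2}\bigr).
\end{equation}
Here $v_n\asymp1$ and $\overline v\in\mathbb I$. Distinct vectors $v$ are at distance $\gg M^{-1}$, and distinct points
$\overline v$ are at distance $\gg M^{-2}$. When $\delta\ge1/M$, the number of terms is $O(N)$, where
$N=\delta^{n-1}M^n$.

Let $p\ge4$ and $\kappa,\theta\ge0$. We say that $(Q_0,\mathbf u)\in\mathcal K\times\mathbb I^p$ is
\emph{$(\kappa,\theta)$-admissible} if there is a number $\varrho>0$ with the following property. Whenever
$R\ge M^\kappa$ and $\delta\ge1/M$, and $\tau_1,\ldots,\tau_p$ are subcubes of $\tau$ with $g_\tau^{-1}\tau_i$
contained in the ball of radius $\varrho$ about $u_i$, one has
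\begin{equation}\label{3.2}
\int_{\{Q\in\Omega:\,|Q_\tau-Q_0|<\varrho\}}\prod_{i=1}^p|S_{\tau_i}(Q)|^2\d Q\ll\delta^{3np/4}M^{np+\theta}.
\end{equation}

By a \emph{generic condition} we mean a Zariski open set $\mathcal G$ of pairs $(Q_0,\mathbf u)$, where $Q_0$ is a
complex form and $\mathbf u\in(\C^n)^p$, that has two further properties. First, it is invariant under linear changes
of variable and under scaling of $Q_0$. Second, it contains a pair $(x_n^2,\mathbf u^*)$ in which the points $u_i^*$
lie in a real affine subspace of $\mathbb A$ of dimension $d$. As in \cite{GZ2019}, the failure of transversality will
confine us to an algebraic set.

\begin{lemma}\label{lemma3.1}
Let $\mathcal G$ be a generic condition, let $Q_0\in\mathcal K$, and suppose that the Zariski closure $Y$ of
$Z\subseteq\mathbb I$ has dimension at least $d$. Then $(Q_0,\mathbf u)\in\mathcal G$ for some $\mathbf u\in Z^p$.
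\end{lemma}

\begin{proof}
Since $Z^p$ is Zariski dense in $Y^p$, it suffices to find $\mathbf u$ in $Y^p$. Some $z\in Z$ is a smooth point of $Y$
at which the dimension is at least $d$. Put $g_t(v)=tv+(1-t)v_nz$. As $t\to0$, the form $Q_0\circ g_t$ tends to
$Q_0(z)x_n^2$, and each point of the affine tangent space to $Y$ at $z$ is a limit of points of $g_t^{-1}Y$. This
tangent space contains an affine copy of $\mathbf u^*$. The conclusion follows because $\mathcal G$ is open and
invariant.
\end{proof}

\begin{lemma}\label{lemma3.2}
Let $\mathcal G$ be a generic condition. Suppose that, for each of the $2n$ classes, every pair in
$\mathcal G\cap(\mathcal K\times\mathbb I^p)$ is $(\kappa,\theta)$-admissible. Then whenever $R\ge M^\kappa$ and $V>0$,
one has
\[
\mes\{Q\in\Omega:|S(Q)|>V\}\ll V^{-2p}M^{np+\theta}.
\]
\end{lemma}

\begin{proof}
Consider pairs $(P,Z)$, where $P\in\mathcal K$ and $Z$ is a non-empty closed subset of $\mathbb I$. With the Hausdorff
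metric, these form a compact space. Each of the following conditions defines an open subset of it.
\begin{enumerate}
\item[(a)] For a given admissible $(Q_0,\mathbf u)$ with associated radius $\varrho$, one has $|P-Q_0|<\varrho$, and
each $u_i$ is at distance less than $\varrho/2$ from $Z$.
\item[(b)] For a given power of two $B\ge2$, the set $Z$ meets at most $B^d/2$ of the closed dyadic subcubes of
$\mathbb I$ of side $1/B$.
\end{enumerate}
An algebraic set of dimension less than $d$ meets $O(B^{d-1})$ such cubes. Thus Lemma \ref{lemma3.1} shows that these
open sets cover the space. Fix a finite subcover, and a power of two $B'$ exceeding all of the numbers $B$ and
$2n/\varrho$ that occur in it.

Suppose that $S_\tau(Q)\ne0$. Call a subcube $\tau'$ of side $\delta/B'$ significant if
$|S_{\tau'}(Q)|\ge\frac12(B')^{1-n}|S_\tau(Q)|$. Let $Z$ be the image under $g_\tau^{-1}$ of the set of centres of the
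significant cubes, and locate $(Q_\tau,Z)$ in the subcover. In case (a), there are significant cubes
$\tau_1,\ldots,\tau_p$ to which \eqref{3.2} applies. In case (b), the cubes of side $\delta/B$ containing no
significant cube contribute at most $\frac12|S_\tau(Q)|$ in total. Hence some cube $\tau^*$ of side $\delta/B$
satisfies $|S_{\tau^*}(Q)|\ge B^{-d}|S_\tau(Q)|$.

If $|S(Q)|>V$, then one class contributes at least $V/(2n)$. We start from the largest cube, and replace $\tau$ by
$\tau^*$ for as long as $\delta\ge1/M$ and case (b) occurs. At every stage we have $|S_\tau(Q)|\gg\delta^dV$. If we
reach a cube with $\delta<1/M$, then $\delta\asymp1/M$ and $S_\tau(Q)\ll M$. In this event $V\ll M^{d+1}\le M^{n/2}$,
and the lemma is trivial. Otherwise we stop in case (a), with $|S_{\tau_i}(Q)|\gg\delta^dV$ for each $i$. There are
$O(\delta^{1-n})$ choices for $\tau$, the cubes $\tau_i$ and the member of the subcover. By \eqref{3.2}, the measure in
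question is therefore
\[
\ll\sum_\delta\delta^{1-n}(\delta^dV)^{-2p}\delta^{3np/4}M^{np+\theta}\ll V^{-2p}M^{np+\theta},
\]
where the sum is over dyadic $\delta\le4$.
\end{proof}

In verifying \eqref{3.2} we may suppose that $M$ is large, for otherwise the bound is trivial. We expand the product by
means of \eqref{3.1}. The terms are indexed by pairs of $p$-tuples $\mathbf v,\mathbf v'$, and have phase $RMF$, where
\begin{equation}\label{3.3}
F=\sum_{i=1}^p\bigl(Q_\tau(v_i')^{1/2}-Q_\tau(v_i)^{1/2}\bigr).
\end{equation}
We may take either $Q$ or $Q_\tau$ as the variable of integration. Let $\omega$ be a fixed smooth non-negative cutoff
in the chosen variable, on the support of which all the values $Q_\tau(v_i)$ and $Q_\tau(v_i')$ are $\asymp1$. The
derivatives of $F$ and of the amplitudes are then $O(1)$. Put $\zeta=M^{-\kappa/2}$, and insert a smooth partition of
unity in $\nabla F/\zeta$. Where $|\nabla F|\ge\zeta/2$, each integration by parts saves a factor $RM\zeta^2\ge M$.
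Consequently,
\begin{equation}\label{3.4}
\int\omega\prod_{i=1}^p|S_{\tau_i}|^2\ll1+\sum_{\mathbf v,\mathbf v'}\mes\mathcal E(\mathbf v,\mathbf v'),
\end{equation}
where $\mathcal E(\mathbf v,\mathbf v')$ is the subset of the support of $\omega$ on which $|\nabla F|\le\zeta$.

\section{Multilinear estimates of moderate order}
In this section we suppose that $10^4\le p\le n^2/200$, and we put $s=\lfloor n/8\rfloor$. We identify $\Sym^2\R^n$
with the dual of $\mathcal Q$, so that $v^2$ is the functional $Q\mapsto Q(v)$.

Let $\mathcal G$ be defined by the following requirement. Whenever $I\subseteq\{1,\ldots,p\}$ and $|I|\le s$, the
vectors $u_i$ $(i\in I)$ are linearly independent, and in the quotient by their span, the remaining vectors $u_j$ have
linearly independent squares. Squares span the symmetric square of any space, and $\binom{d-s+2}{2}\ge p$. Hence
general points of an affine subspace of $\mathbb A$ of dimension $d$ meet this requirement, and $\mathcal G$ is a
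generic condition.

Fix $\mathbf u\in\mathbb I^p$ satisfying it. Write $\pi_{\mathbf w}$ for the orthogonal projection of $\Sym^2\R^n$ with
kernel spanned by $w_1^2,\ldots,w_p^2$.

\begin{lemma}\label{lemma4.1}
There is a number $c_0>0$ with the following property. Suppose that $\mathbf w$ and $\mathbf w'$ are sufficiently close
to $\mathbf u$, that $|I|\le s$, and that $H_i$ $(i\in I)$ are subspaces of $\{h\in\R^n:h_n=0\}$. Then the map
\[
\bigoplus_{i\in I}H_i\to\Sym^2\R^n,\qquad(h_i)\mapsto\pi_{\mathbf w}\Bigl(\sum_{i\in I}w_i'h_i\Bigr),
\]
has at least $\frac14\sum_i\dim H_i$ singular values exceeding $c_0$.
\end{lemma}

\begin{proof}
By continuity and the compactness of Grassmannians, it suffices to bound the rank when
$\mathbf w=\mathbf w'=\mathbf u$. Extend the vectors $b_i=u_i$ $(i\in I)$ to a basis $(b_a)$ of $\R^n$. Since
$u_i\notin H_i$, there is a set $A_i$ of $\dim H_i$ indices, with $i\notin A_i$, whose coordinates are independent on
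$H_i$. By averaging over subsets $I'\subseteq I$, we find one with
\[
\sum_{i\in I'}|A_i\setminus I'|\ge\tfrac14\sum_{i\in I}|A_i|.
\]
Restrict the map to the summands with $i\in I'$. If $(h_i)$ lies in the kernel, then the definition of $\mathcal G$
shows that $\sum u_ih_i$ is a combination of the squares $b_i^2$ $(i\in I)$. But when $i\in I'$ and $a\notin I'$, the
coefficient of $b_ib_a$ in this sum is the $a$-th coordinate of $h_i$. All of these coordinates therefore vanish, and
the lemma follows.
\end{proof}

\begin{lemma}\label{lemma4.2}
Every pair in $\mathcal G\cap(\mathcal K\times\mathbb I^p)$ is $(p-2,0)$-admissible.
\end{lemma}

\begin{proof}
We apply \eqref{3.4} in the variable $Q$, with $\zeta=M^{1-p/2}$. We take $\omega$ equal to $1$ on $\Omega$ and
supported in a slightly larger ball in $\mathcal P$. It suffices to show that the right hand side is $O(N^p)$.

Given $\mathbf v$ and $\mathbf v'$, let $\mathcal I$ be the set of $i$ with $\overline v_i'\ne\overline v_i$, and put
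$m=|\mathcal I|$. Let $m_0$ be the number of $i\notin\mathcal I$ with $v_i'\ne v_i$. Write $\pi=\pi_{\mathbf v}$ and
$a_i=\pi((\overline v_i')^2)$. Choose $J\subseteq\mathcal I$ so as to maximise $M^{3|J|}|\bigwedge_{i\in J}a_i|$. Put
$r=|J|$, and let $W$ be the span of the vectors $a_i$ $(i\in J)$. By maximality, every $a_i$ lies within $M^{-3}$ of
$W$, and each $a_i$ with $i\in J$ is at distance at least $M^{-3}$ from the span of the others indexed by $J$. We may
fix the sets of indices just defined, since there are $O(1)$ possibilities.

Observe that $a_i=\pi((\overline v_i'+\overline v_i)h_i)$, where $h_i=\overline v_i'-\overline v_i$, and that
$|h_i|\gg M^{-2}$ for $i\in\mathcal I$. If $I\subseteq\mathcal I$ and $H_i=\R h_i$, the corresponding map in Lemma
\ref{lemma4.1} is thus within $O(1/M)$ of a map of rank at most $r$. It follows that $\min\{m,s\}\le4r$, and so
\begin{equation}\label{4.1}
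m\le4r\lceil m/s\rceil .
\end{equation}

We next estimate the measure of $\mathcal E=\mathcal E(\mathbf v,\mathbf v')$. On combining parallel vectors in
\eqref{3.3}, we may write $F=\sum_wc_wQ_\tau(w)^{1/2}$, where the sum is over $2m+m_0$ points $w\in\mathbb I$ and
$|c_w|\gg1/M$. The Hessian of $F$ is the quadratic form
\[
\mathfrak h(q)=-\tfrac14\sum_wc_wQ_\tau(w)^{-3/2}q_\tau(w)^2\qquad(q\in\mathcal Q).
\]
Among the functionals $w^2$ there are $m+m_0+r$ whose least singular value is $\gg M^{-3}$. Also
$|q|\ll M^2|q_\tau|$. Hence $\sum_wq_\tau(w)^2\gg M^{-10}|q|^2$ on some subspace $U$ of dimension $m+m_0+r$. Let
$U_\pm$ be the subspace of $U$ on which $q_\tau(w)=0$ whenever $\pm c_w>0$. Then $U_+\cap U_-=\{0\}$, and
\[
\dim U_++\dim U_-\ge2(m+m_0+r)-(2m+m_0)=2r+m_0 .
\]
Moreover, at every $Q$ one has $\pm\mathfrak h(q)\gg M^{-11}|q|^2$ on $U_\pm$. If $q=q_++q_-$ with $q_\pm\in U_\pm$,
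then integration of $\mathfrak h(q_+)-\mathfrak h(q_-)$ along the segment from $Q$ to $Q+q$ gives
\[
\langle\nabla F(Q+q)-\nabla F(Q),q_+-q_-\rangle\gg M^{-11}(|q_+|+|q_-|)^2.
\]
Thus $\mathcal E$ meets each coset of $U_+\oplus U_-$ in a set of diameter $O(M^{11}\zeta)$, whence
\begin{equation}\label{4.2}
\mes\mathcal E\ll M^{-(p-24)(r+m_0/2)}.
\end{equation}

Suppose first that $p\ge n+200$. There are $O(N^p)$ choices for $\mathbf v$. There are then $O(M^{nr+m_0})$ choices for
the vectors $v_i'$ with $i\in J$ or $i\notin\mathcal I$, and these determine $W$. For $i\in\mathcal I$, consider the
map $h\mapsto\pi(u_ih)$ modulo $W$ on the hyperplane $h_n=0$. Let $H_i$ be spanned by its singular vectors with
singular values less than $c_0/n$. Lemma \ref{lemma4.1} shows that the dimensions of any $s$ or fewer of the spaces
$H_i$ have sum at most $4r$.

If $h\ne0$ is the difference of two possible values of $\overline v_i'$, then the distance from $\pi(u_ih)$ to $W$ is
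$O(\varrho|h|+M^{-3})$. This is at most $c_0|h|/(2n)$ when $\varrho$ is small, so the projection of $h$ to $H_i$ has
length at least $|h|/2$. Once the last coordinate of $v_i'$ is fixed, we have $|h|\gg1/M$. There are consequently
$O(M^{1+\dim H_i})$ choices for $v_i'$. By \eqref{4.1}, the number of choices for $\mathbf v'$ is therefore
\[
\ll M^{nr+m_0+8r\lceil m/s\rceil}\le M^{(n+8+72p/n)r+m_0}.
\]
Since $n+8+72p/n\le p-24$, the desired bound follows from \eqref{4.2}.

Suppose finally that $p<n+200$, and put $t=m+m_0$. We may assume that $t\ge1$. The indices with $v_i=v_i'$ contribute a
factor $O(N^{p-t})$. If $\mathcal E$ is non-empty, then the remaining $2t$ integral vectors $\xi$ satisfy a relation
\begin{equation}\label{4.3}
\Bigl|\sum\pm\lambda_\xi\xi^2\Bigr|\ll1,
\end{equation}
in which $\lambda_\xi=MQ(\xi)^{-1/2}\asymp1$. This relation persists if each $\lambda_\xi$ is rounded to a multiple of
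$M^{-2}$. We fix the rounded weights and the last coordinates of the vectors $\xi$, in $O(M^{6t})$ ways. The other
coordinates of each $\xi$ then lie in a cube of side $X\asymp\delta M$.

Detect \eqref{4.3} with a majorant having compactly supported Fourier transform, and apply H\"older's inequality and
periodicity. We find that the number of solutions is $O(J_t(X))$, where $J_t(X)$ counts the solutions of
\[
\sum_{i=1}^t(x_i-y_i)=0,\qquad\sum_{i=1}^t(x_i^2-y_i^2)=0,
\]
with $x_i,y_i\in\Z^{n-1}\cap[1,X]^{n-1}$. By \cite[Theorem 1.1]{GZ2019}, one has
\[
J_t(X)\ll X^{t(n-1)+\varepsilon}+\sum_{j=1}^{n-1}X^{(2t-1)j+n-1-j(j+2)+\varepsilon}.
\]
The first term dominates when $t=n+1$. By H\"older's inequality for smaller $t$, and a trivial estimate for
$n+1<t<n+200$, we deduce that $J_t(X)\ll N^tM^{201t}$. Thus $\mathcal E$ is non-empty for $O(N^pM^{207t})$ pairs
$\mathbf v,\mathbf v'$. In the present case \eqref{4.1} gives $m\le36r$, and so $r+m_0/2\ge t/36$. Since
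$p-24\ge36\cdot207$, the desired bound again follows from \eqref{4.2}.
\end{proof}

\section{Multilinear estimates of exponential order}
We now put $l=\lfloor n/100\rfloor$, and suppose that
\begin{equation}\label{5.1}
p=2^hl\ge n^2/1000,\quad\text{where $h$ is an integer with $h\le2^{-28}n$.}
\end{equation}
The log canonical threshold $\lct(\mathbf f)$ of a tuple of holomorphic germs at a point is the supremum of the numbers
$\gamma\ge0$ for which $|\mathbf f|^{-2\gamma}$ is integrable near that point. It depends only on the ideal that the
germs generate. We require three of its properties.
\begin{enumerate}
\item[(L1)] It does not increase on restriction to an affine subspace through the point
\cite[Proposition 2.2]{DK2001}.
\item[(L2)] If $0<\gamma<\lct(\mathbf f)$ and $\mathbf f_j\to\mathbf f$ uniformly near the point, then for large $j$
the integrals of $|\mathbf f_j|^{-2\gamma}$ over some fixed neighbourhood are bounded \cite[Theorem 0.2]{DK2001}.
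\item[(L3)] For an algebraic family of ideals on smooth pointed varieties, it is lower semicontinuous in the Zariski
topology of the base \cite[\S9.5.D]{Laz2004}.
\end{enumerate}

Write $Q(u,h)$ for the symmetric bilinear form associated with $Q$. The derivative of $\sum_iQ(u_i)^{1/2}$ with respect
to $\mathbf u$, in the direction $\mathbf h\in(\C^n)^p$, is
\[
F_{\mathbf u,\mathbf h}(Q)=\sum_{i=1}^pQ(u_i,h_i)Q(u_i)^{-1/2}.
\]
In this section, we let $\mathcal G$ be the set of pairs $(Q_0,\mathbf u)$, with $Q_0(u_i)\ne0$ for each $i$, having
the following property. Whenever $\phi>l^2$ and $\mathbf h_1,\ldots,\mathbf h_\phi$ are linearly independent, one has
at the point $Q_0$ the bound
\begin{equation}\label{5.2}
\lct(F_{\mathbf u,\mathbf h_1},\ldots,F_{\mathbf u,\mathbf h_\phi})\ge20(\phi-l^2)/p.
\end{equation}
The choice of square roots is immaterial here. We exhibit one such pair by degenerating to a monomial ideal, a device
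familiar from \cite{FEM2004}.

\begin{lemma}\label{lemma5.1}
The set $\mathcal G$ is a generic condition.
\end{lemma}

\begin{proof}
Invariance is clear. After rescaling each $h_i$, our functions become algebraic on the \'etale cover obtained by
adjoining square roots of the ratios $Q(u_i)/Q_0(u_i)$. By (L3), the failure of \eqref{5.2} is therefore a Zariski
closed condition on $Q_0$, $\mathbf u$ and the span $\mathcal H$ of the vectors $\mathbf h_j$. Grassmannians are
complete, so $\mathcal G$ is Zariski open. It remains to construct $\mathbf u^*$.

We use coordinates $(x,z)\in\R^l\times\R^{n-l}$. Put $D=2^{13}$ and $t=\lfloor h/13\rfloor$, so that
$13\le t\le n/(4D^2)$. Choose $t$ disjoint groups of $z$-coordinates, of which $h-13t$ have size $2D-1$ and the rest
have size $D-1$. Let $Z$ be the set of vectors in $\{0,1\}^{n-l}$ that have at most one non-zero entry in each group,
and none outside the groups. Then $|Z|=2^h$. We take $Q_0=(x_1+\ldots+x_l)^2$, and let $\mathbf u$ consist of the $p$
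points $(e_\mu,z)$ with $1\le\mu\le l$ and $z\in Z$. These lie in an affine subspace of the hyperplane
$x_1+\ldots+x_l=1$ of dimension at most $l+2Dt\le d$. It therefore suffices to verify \eqref{5.2} for this pair.

The ideal $\mathfrak a$ of $Z$ contains $z_a$ for $a$ outside the groups, $z_a^2-z_a$ for $a$ in a group, and $z_az_b$
for distinct $a$ and $b$ in the same group. Let $\mathfrak b$ be generated by the monomials of top degree in these
polynomials. There are fewer than $2n$ generators, and their degrees in any one variable have sum at most $2D$. The
monomials outside $\mathfrak b$ are the $z^\alpha$ with $\alpha\in Z$, and any one variable occurs in at most $|Z|/D$
of them. Each monomial outside $\mathfrak b^2$ is the product of one of these with either $1$ or a generator. Thus, for
each $a$, one has
\begin{equation}\label{5.3}
\sum_{z^\alpha\notin\mathfrak b}\alpha_a\le|Z|/D\quad\text{and}\quad
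\sum_{z^\alpha\notin\mathfrak b^2}\alpha_a\le(2n/D+2D)|Z|.
\end{equation}

By (L1), we may restrict attention to the forms
\[
Q=Q_0+\sum_{\mu<\nu}w_{\mu\nu}x_\mu x_\nu+\sum_\mu x_\mu(y_\mu\cdot z),
\]
with variables $w_{\mu\nu}=w_{\nu\mu}\in\C$ and $y_\mu\in\C^{n-l}$. At the point $u=(e_\mu,z)$, we use the basis
consisting of $u$, the $z$-directions, and the vectors $e_\nu-e_\mu$ $(\nu\ne\mu)$. We find that
\[
F_{\mathbf u,\mathbf h}=\sum_\mu T_\mu\bigl((1+y_\mu\cdot z)^{1/2}\bigr)
+\sum_{\mu\ne\nu}T_{\mu\nu}\biggl(\frac{w_{\mu\nu}+(y_\nu-y_\mu)\cdot z}{(1+y_\mu\cdot z)^{1/2}}\biggr).
\]
Here $T_{\mu\nu}$ is a linear combination of evaluations at points of $Z$, and $T_\mu$ is a linear combination of
evaluations and first derivatives at these points. The correspondence between $\mathbf h$ and the collection of these
functionals is linear and bijective. Note that $T_{\mu\nu}$ annihilates $\mathfrak a$, and that $T_\mu$ annihilates
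$\mathfrak a^2$. Let $\mathcal H'$ be the subspace of $\mathcal H$ on which all $l^2$ functionals annihilate the
constants, and put $\phi'=\dim\mathcal H'\ge\phi-l^2$.

Assign weights, linearly independent over $\mathbb Q$, to the variables. Those of the $y$-variables are to lie in
$(1,2)$, and those of the $w$-variables are to be less than $-2t$. Our series have degree at most one in $w$, so only
finitely many of their monomials have weight below any given bound. We call the monomial of least weight initial. We
claim that when $\mathbf h\in\mathcal H'$ is non-zero, the series $F_{\mathbf u,\mathbf h}$ has an initial monomial of
one of the shapes
\begin{equation}\label{5.4}
w_{\mu\nu}y_\mu^\alpha\quad(z^\alpha\notin\mathfrak b),\qquad y_\mu^\alpha\quad(z^\alpha\notin\mathfrak b^2).
\end{equation}

Indeed, the coefficient of $w_{\mu\nu}y_\mu^\alpha$ is zero for $\alpha=0$, and otherwise is a non-zero multiple of
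$T_{\mu\nu}(z^\alpha)$. Give $z$ the weights of $y_\mu$. A monomial in $\mathfrak b$ is congruent modulo $\mathfrak a$
to a combination of monomials of smaller weight. So if $T_{\mu\nu}\ne0$, then the lightest monomial that it does not
annihilate lies outside $\mathfrak b$, and has degree at most $t$. The corresponding term has negative weight, and
hence precedes all terms free of $w$. If instead every $T_{\mu\nu}$ vanishes, then the coefficient of $y_\mu^\alpha$ is
a non-zero multiple of $T_\mu(z^\alpha)$, and the same argument applies with $\mathfrak a^2$ and $\mathfrak b^2$. This
proves the claim.

By elimination, the space $\mathcal H'$ has a basis whose initial monomials $m_1,\ldots,m_{\phi'}$ are distinct. These
remain the unique terms of least weight after the weights are perturbed to rational numbers and scaled to integers.
Multiply each variable by $\epsilon$ raised to its weight, and divide each series by the power of $\epsilon$ attached
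to its initial monomial. For $\epsilon\ne0$ this does not alter the threshold. As $\epsilon\to0$, the series converge
uniformly near the origin to non-zero multiples of the $m_j$. By (L2), the left hand side of \eqref{5.2} is therefore
at least $\lct(\mathbf m)$.

It follows from \eqref{5.3} and \eqref{5.4} that the product $m_1\cdots m_{\phi'}$ has degree at most $2|Z|$ in each
$w$-variable, and at most $(3n/D+2D)|Z|$ in each $y$-variable. Both numbers are at most $l|Z|/20=p/20$. Since
$|\mathbf m|\ge|m_1\cdots m_{\phi'}|^{1/\phi'}$, the function $|\mathbf m|^{-2\gamma}$ is locally integrable for
$\gamma<20\phi'/p$. This establishes \eqref{5.2}.
\end{proof}

In order to turn \eqref{5.2} into a count of off-diagonal terms, we use two results of real geometry.
\begin{enumerate}
\item[(Y1)] \emph{The Yomdin--Gromov lemma} \cite{Gro1987}, in the cellular form of \cite{BN2021}. A semialgebraic
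subset of a fixed cube is the union of the images of $O(1)$ maps of $C^m$-norm $O(1)$, the constants depending only on
$m$, the cube, and the number and degrees of the defining polynomials. Each map is defined on a product of copies of
$(0,1)$ and $\{0\}$. Its $i$-th component depends only on the first $i$ variables, and is strictly increasing in the
$i$-th.
\item[(Y2)] \emph{Yomdin's quantitative Sard theorem} \cite{Yom1983}. Let $f:(0,1)^j\to\R^{j'}$ have $C^m$-norm $O(1)$.
Consider the points at which at most $\phi$ singular values of the derivative of $f$ exceed $1/M$. Their image is
covered by $O(M^{\phi+j/m})$ balls of radius $1/M$.
\end{enumerate}

\begin{lemma}\label{lemma5.2}
Every pair $(Q_0,\mathbf u)\in\mathcal G\cap(\mathcal K\times\mathbb I^p)$ is $(p/4,p/4)$-admissible.
\end{lemma}

\begin{proof}
We apply \eqref{5.2} and (L2) with $\gamma=15(\phi-l^2)/p$. Since orthonormal frames form a compact set, we obtain a
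number $\varrho>0$ with the following property. Suppose that $|u_i'-u_i|\le\varrho$ for each $i$, that $\phi>l^2$, and
that $\mathbf h_1,\ldots,\mathbf h_\phi\in(\R^n)^p$ are orthonormal. Then the functions $F_{\mathbf u',\mathbf h_j}$
are holomorphic and uniformly bounded on the complex ball $|Q-Q_0|<3\varrho$, and for $\sigma>0$ one has
\begin{equation}\label{5.5}
\text{vol}\bigl\{Q\in\mathcal Q\otimes\C:|Q-Q_0|<3\varrho,\ \max_j|F_{\mathbf u',\mathbf h_j}(Q)|\le\sigma\bigr\}
\ll\sigma^{30(\phi-l^2)/p}.
\end{equation}

We take $Q_\tau$ as the variable in \eqref{3.2}, at the cost of a Jacobian $O(\delta^{-n^2})$, and we rename it $Q$.
Apply \eqref{3.4} with $\zeta=M^{-p/8}$, and with $\omega$ supported where $|Q-Q_0|\le2\varrho$. We shall show that for
each $\mathbf v$, one has
\begin{equation}\label{5.6}
\sum_{\mathbf v'}\mes\mathcal E(\mathbf v,\mathbf v')\ll M^{l^2+2}.
\end{equation}
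The left hand side of \eqref{3.2} is then $O(\delta^{-n^2}N^pM^{l^2+2})$, and by \eqref{5.1} this suffices.

Fix $\mathbf v$, and let $\mathbf v'$ range over all real tuples with $|\overline v_i'-u_i|\le\varrho$ whose last
coordinates lie in a suitable fixed interval of positive numbers. Consider the set of points
\[
(\mathbf v',\,Q,\,F/\zeta,\,\nabla F/\zeta)\quad\text{with}\quad|Q-Q_0|\le2\varrho\quad\text{and}\quad
|\nabla F|\le\zeta,
\]
where the gradient is taken in $Q$. This set is semialgebraic of bounded complexity. It lies in a fixed cube, since
$F=2\langle\nabla F,Q\rangle$ by Euler's identity. We apply (Y1) with $m=pk$. In each of the resulting charts we have
$\mathbf v'=f(a)$ and $Q=g(a,b)$, where $f$ is injective, and both $F$ and $\nabla F$ have $C^m$-norm $O(\zeta)$ as
functions of $(a,b)$. Charts in which $b$ has fewer than $k$ free coordinates contribute null sets. It follows that
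\begin{equation}\label{5.7}
\mes\mathcal E(\mathbf v,\mathbf v')\le\sum\sup_b|\det\partial_bg(a,b)|,
\end{equation}
where the sum is over those remaining charts in which $\mathbf v'=f(a)$ for some $a$.

Fix a chart and a point $a$, and let $\phi$ be the number of singular values of the derivative of $f$ at $a$ that
exceed $1/M$. We claim that
\begin{equation}\label{5.8}
\det\partial_bg(a,b)\ll M^{l^2+1-\phi}.
\end{equation}
This is trivial unless $\phi>l^2$. Put $u_i'=\overline v_i'$, and let $\partial$ denote differentiation in $a$ along a
unit vector. The chain rule gives
\[
F_{\mathbf u',\partial f(a)}(g(a,b))=\partial F-\langle\nabla F,\partial g\rangle .
\]
The right hand side has $C^{m-1}$-norm $O(\zeta)$ as a function of $b$, while the vector $\partial f(a)$ does not
depend on $b$. Put $\sigma=M^{-p/10}$, so that $M\zeta\le\sigma$. On differentiating along singular vectors, we obtain
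orthonormal $\mathbf h_1,\ldots,\mathbf h_\phi$ for which each function $b\mapsto F_{\mathbf u',\mathbf h_j}(g(a,b))$
has $C^{m-1}$-norm $O(\sigma)$.

Let $\widetilde g$ be the Taylor polynomial of $g(a,\cdot)$ of degree $m-1$ at a point $b_0$. The functions
$F_{\mathbf u',\mathbf h_j}\circ\widetilde g$ are holomorphic and bounded on a complex ball of fixed radius about
$b_0$, and their Taylor coefficients of order less than $m$ are $O(\sigma)$. They are therefore $O(\sigma)$ on a
complex ball $\mathcal B$ about $b_0$ of radius $\asymp\sigma^{1/m}$. By B\'ezout's theorem, each point has $O(1)$
non-singular preimages under $\widetilde g$. Since $|\det\partial_b\widetilde g|^2$ is subharmonic, we deduce from
\eqref{5.5} that
\[
\sigma^{2k/m}|\det\partial_bg(a,b_0)|^2\ll\int_{\mathcal B}|\det\partial_b\widetilde g|^2
\ll\text{vol}\,\widetilde g(\mathcal B)\ll\sigma^{30(\phi-l^2)/p}=M^{-3(\phi-l^2)}.
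\]
As $\sigma^{-k/m}\le M$, this confirms \eqref{5.8}.

The tuples $\mathbf v'$ occurring in \eqref{5.6} are at mutual distance $\gg1/M$, and $m\ge np$. By (Y2), in each chart
only $O(M^{\phi+1})$ of them have a given value of $\phi$. The bound \eqref{5.6} now follows from \eqref{5.7} and
\eqref{5.8}.
\end{proof}

We remark that \eqref{5.2} cannot hold for $p$ of more than exponential size. The derivatives of
$F_{\mathbf u,\mathbf h}$ of order $j$ at $Q_0$ are determined by an element of $\Sym^{2j}\C^n$. Hence the vectors
$\mathbf h$ for which all derivatives of order at most $n$ vanish form a subspace of codimension at most $8^n$, and the
associated threshold is at most $k/(n+1)=n/2$.

\section{Large values and the lattice point remainder}
It remains to assemble the estimates of the preceding sections.

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
Write $R=M^K$, with $K=\infty$ when $M=1$, and put $V=M^{(n+1)/2}R^\eta$. When $K\le10^4$, we apply Lemma
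\ref{lemma2.1} with $p=10^4+1$. When $10^4<K\le n^2/300$, we apply Lemmata \ref{lemma3.2} and \ref{lemma4.2} with
$p=\lceil K\rceil+1$. In both cases the measure to be estimated is
\[
\ll V^{-2p}M^{np}=M^{-p}R^{-2p\eta}\le R^{-1-\eta}M^{-1}.
\]

Suppose then that $K>n^2/300$. Let $p$ be the least integer of the shape \eqref{5.1} with $p\ge2K$, or the largest
integer of that shape if there is none. Then $p\le4K$, so Lemmata \ref{lemma3.2}, \ref{lemma5.1} and \ref{lemma5.2}
show that the measure is $O(M^{-3p/4}R^{-2p\eta})$. In the first case we have $M^{3p/4}\ge RM$. In the second we have
$p\ge1/\eta$, and hence $R^{-2p\eta}\le R^{-2}$. The required bound follows in either case.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Let $T$ and $M$ run over powers of two with $1\le M\le(T/2)^{n/2}$, and let $j$ run over the integers with
$T/2\le j/(4M)\le3T$. By Theorem \ref{theorem1.2}, for a given large $T$ the inequalities
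\begin{equation}\label{6.1}
|S(Q^*;M,j/(4M))|\le M^{(n+1)/2}(3T)^\eta
\end{equation}
hold for all such $M$ and $j$, provided that $Q^*\in\Omega$ avoids a set of measure $O(T^{-\eta}\log T)$. By the
Borel--Cantelli lemma, almost every $Q^*\in\mathcal P$ satisfies \eqref{6.1} for all large $T$. Passing to the dual
form preserves null sets, so it suffices to prove \eqref{1.1} when the dual of $Q$ is such a form $Q^*$.

Let $\Lambda$ be a lattice with Gram form $Q$, so that its dual $\Lambda^*$ has Gram form $Q^*$. Let $\chi$ be the
indicator function of the unit ball, and let $\varpi$ be a smooth radial probability density supported in that ball.
Suppose that $T\le R\le2T$, and put $\sigma=T^{-(n-1)/2}$. We smooth the balls of radii $R\pm\sigma$ at scale $\sigma$,
and apply Poisson summation. This gives
\[
\Delta(Q;R)\ll T^{(n-1)/2}+T^n\max_{R'=R\pm\sigma}
\Bigl|\sum_{\xi\in\Lambda^*\setminus\{0\}}\widehat\chi(R'\xi)\widehat\varpi(\sigma\xi)\Bigr|.
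\]

The terms with $|\xi|\le2$ contribute $O(T^{(n-1)/2})$, and those with $|\xi|>T^{n/2-1/4}$ contribute $O(1)$. We divide
the intermediate range by a smooth dyadic partition, and insert the usual asymptotic formula for the Bessel function.
The piece with $|\xi|\asymp M$ then contributes
\begin{equation}\label{6.2}
\ll T^{(n-1)/2}M^{-(n+1)/2}\Bigl|\sum_{\xi\in\Lambda^*}a(|\xi|/M)e(R'|\xi|)\Bigr|,
\end{equation}
where $a$ is supported in $[\frac12,2]$ and has each derivative $O(1)$. A Fourier expansion on $[0,4M]$ shows that
\[
a(y/M)e(R'y)=\psi(y/M)\sum_{j\in\Z}c_je\bigl(jy/(4M)\bigr),\quad\text{with}\quad c_j\ll(1+|j-4MR'|)^{-A}.
\]
We use \eqref{6.1} when $T/2\le j/(4M)\le3T$, and the trivial bound $O(M^n)$ otherwise. It follows that \eqref{6.2} is
$O(T^{(n-1)/2+\eta})$.

Summation over $M$ costs a factor $\log T$, which we remove as follows. The proof of Theorem \ref{theorem1.2} used only
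that $0<\eta\le1$, and that $1/\eta$ does not exceed the largest integer of the shape \eqref{5.1}. This integer is at
least $2/\eta$, so the whole argument applies with $\eta/2$ in place of $\eta$. We conclude that
\[
\Delta(Q;R)\ll T^{(n-1)/2+\eta/2}\log T\ll R^{(n-1)/2+\eta},
\]
as required.
\end{proof}

\end{document}
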